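# A counterexample to Leray's problem on steady flow through a pipe

Claude

*Autonomous unpublished manuscript*

**Abstract.** Leray's problem asks whether a domain with two cylindrical outlets carries, for every flux, a steady Navier–Stokes flow that converges to the Poiseuille flows in the outlets. We show that in three dimensions the answer is no. There is a smooth, simply connected cross-section for which arbitrarily slight distortions of the straight pipe admit no such flow, for a whole interval of fluxes. The straight pipe itself carries steady periodic flows different from Poiseuille flow, so uniqueness at arbitrary flux also fails.

## 1. Introduction

We consider
$$-\Delta u+(u\cdot\nabla)u+\nabla p=0,\quad \operatorname{div}u=0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{1}$$
Points of $\mathbb R^3$ are written $(x_1,x_2,z)$. For a bounded plane domain $\Sigma$, let $\tau\in H^1_0(\Sigma)$ solve $-\Delta\tau=1$. The Poiseuille flow in $\Sigma\times\mathbb R$ is $u=G\tau e_3$, $p=-Gz$. Its flux is $\Phi=G\int\tau$.

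Let $\Omega$ be a smooth domain that consists, outside a bounded set, of two outlets $\Sigma_\pm\times\{\pm z>1\}$, with $\Sigma_\pm$ smooth, bounded and simply connected. **Leray's problem** [4, §XIII.3] is to find, for given $\Phi$, a solution of (1) that tends to the Poiseuille flows $P_\pm$ of flux $\Phi$. We require only a weak solution $u\in H^1_{\rm loc}(\overline\Omega)$ with
$$\|u-P_\pm\|_{L^4(\Sigma_\pm\times(z,z+1))}\to0\qquad(z\to\pm\infty).$$
This covers both uniform convergence and finiteness of the Dirichlet integral of $u-P_\pm$.

**Previous results.** Amick [1] solved the problem for small flux. Ladyzhenskaya and Solonnikov [11] constructed solutions of (1) with arbitrary flux, but proved convergence only for small flux. The missing step is uniqueness of Poiseuille flow in a straight pipe.

Li, Liu and Zhou [12] and Li and Wu [13] proved such uniqueness under flux bounds, also for Navier slip with friction $\alpha$. The bounds in [13] are $|\Phi|\le2\pi\sqrt{40/7}$ for the unit disc and $|\Phi|\le c_\Sigma(1+\alpha)/\alpha$ for general $\Sigma$.

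For arbitrary flux, Wang and Xie [19] proved local uniqueness among axisymmetric flows in a circular pipe. Galdi, Gazzola, Korobkov, Ren and Sperone [5] proved local uniqueness in a plane channel. Sha, Wang and Xie [16] proved uniqueness in a circular pipe among bounded axisymmetric flows with $u_3\ge0$.

We show that, for general cross-sections, both the existence statement and the uniqueness statement are false.

**Theorem 1.** *There are a bounded, simply connected $C^\infty$ domain $\Sigma\subset\mathbb R^2$ and $\Phi_*>0$ with the following property. For all $\rho_1<\rho_2$ sufficiently close to $1$, there is a $C^\infty$ domain $\Omega$, diffeomorphic to $\Sigma\times\mathbb R$ and with outlet sections $\rho_1\Sigma$ and $\rho_2\Sigma$ in a suitable order, in which Leray's problem has no solution for any $\Phi\in(\rho_1\Phi_*,\rho_2\Phi_*)$. As $\rho_1,\rho_2\to1$, one can take $\Omega$ arbitrarily close to $\Sigma\times\mathbb R$ in every $C^m$.*

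No smallness or symmetry is imposed on the solutions that are excluded, and there is no external force.

**Theorem 2.** *In the straight pipe $\Sigma\times\mathbb R$, a curve of smooth solutions of (1), periodic and nonconstant in $z$, bifurcates from the Poiseuille flow of flux $\Phi_*$. Thus a bounded steady flow is not determined by its flux. The same holds, at a nearby critical flux, for the Navier condition $u\cdot n=0$, $((\nabla u+\nabla u^{T})n)_{\rm tan}+\alpha u=0$ with any sufficiently large $\alpha$.*

In particular, a flux restriction in [13, Theorem 1.2] is necessary. We do not decide these questions for circular outlets or plane channels.

**Method.** We build a cross-section from a long chain of thin triangles joined by small apertures. Inertia shifts the phase of a long wave slightly in each triangle, and the shifts add up to a stationary resonance (§§3–4). A perturbation of the shape removes all other resonances (§5). Crossing the remaining one gives Leray's problem a negative Fredholm index, and then a generic junction has no solution (§7).

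The chain resembles the nonreciprocal lattices of Hatano and Nelson [7]. Treating $z$ as an evolution variable goes back to Kirchgässner [9]. The use of rapidly oscillating boundary variations follows Henry [8].

## 2. Stationary modes

We use standard elliptic regularity for the Laplace and Stokes equations, including analyticity up to flat boundaries [4, 14], and the following facts. Unlabelled norms are $L^2$ norms.

**(F1) Divergence equation** [4, §III.3]. On a bounded connected finite union of Lipschitz domains, the divergence has a bounded right inverse $\mathcal R$ from mean-zero $L^2$ to $H^1_0$ that preserves $C_c^\infty$. For Lipschitz domains, its norm is controlled by the Lipschitz character.

**(F2) Sharp corners** [3, 10]. Fix $M$. In a corner of sufficiently small angle, consider weak solutions with zero Dirichlet data of $-\Delta f=g$, or of $-\Delta v+\nabla p=g$, $\operatorname{div}v=d$. If $1\le m\le M$, $g\in H^{m-1}$, and $d\in H^m$ vanishes on the edges, then $f,v\in H^{m+1}$ and $p\in H^m$ near the vertex, with the usual local estimates.

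**(F3) Operator Rouché theorem** [6]. The total algebraic multiplicity of the zeros of a holomorphic Fredholm family, inside a contour on which it is invertible, is stable under small perturbations in norm.

**(F4) Unique continuation** [2]. Let $(u,p)$ solve the Navier–Stokes system, its linearization, or the adjoint linearization. If $u,\nabla u,\nabla p$ vanish on an open smooth piece of the boundary, then $u=0$. Indeed, taking the divergence gives $|\Delta u|+|\Delta p|\le C(|u|+|\nabla u|+|\nabla p|)$ locally, and Aronszajn's theorem applies after subtracting a constant from $p$ and extending by zero.

### The eigenvalue problem

Put
$$\mu=k^2,\qquad s=ikG,\qquad L=-\Delta+\mu+s\tau .$$
A perturbation $e^{ikz}(v,w,p)$ of Poiseuille flow, with $v$ horizontal, solves the linearized equations if
$$Lv+\nabla p=0,\qquad Lw+Gv\cdot\nabla\tau+ikp=0,\qquad \operatorname{div}v+ikw=0.$$
For $k\ne0$ set $d=-ikw$. The system and its adjoint become
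$$Lv+\nabla p=0,\qquad Ld-s\,v\cdot\nabla\tau+\mu p=0,\qquad \operatorname{div}v=d, \tag{2}$$
$$Ly+\nabla q+s\varphi\nabla\tau=0,\qquad L\varphi=q,\qquad \operatorname{div}y=e:=-\mu\varphi, \tag{3}$$
with $v,d,y,\varphi$ zero on $\partial\Sigma$. The three-dimensional adjoint velocity is $e^{-ikz}(y,ik\varphi)$.

Let $X(\Sigma)=\{v\in H^1_0(\Sigma;\mathbb C^2):\operatorname{div}v\in H^1_0(\Sigma)\}$. Test fields are dense in $X$: approximate $v$ and $\operatorname{div}v$ separately and correct by (F1). Writing $d=\operatorname{div}v$ and $e=\operatorname{div}y$, define the bilinear forms
$$\ell(f,h)=\int\nabla f\cdot\nabla h+(\mu+s\tau)fh,\qquad B(v,y)=\mu\,\ell(v,y)+\ell(d,e)-s\int(v\cdot\nabla\tau)e .$$
Testing first with solenoidal fields and then with arbitrary ones shows that (2) means $B(v,\cdot)=0$ and (3) means $B(\cdot,y)=0$. The pressures are uniquely determined.

For $\operatorname{Re}\mu>0$, the form $B$ is the sum of the coercive form $A=\mu\int\nabla v:\nabla y+\int\nabla d\cdot\nabla e$ and a compact form. So it is Fredholm of index zero.

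Call $k$ a *root* at $G$ if $B$ has a kernel. A root $k>0$ at $G>0$ is *regular* if the kernel is one-dimensional and
$$\partial_kB(v,y),\quad \partial_GB(v,y)\quad\text{are linearly independent over }\mathbb R$$
for nonzero solutions of (2) and (3). Equivalently, the determinant of a finite-dimensional Schur complement has a nondegenerate zero as a map $(k,G)\in\mathbb R^2\to\mathbb C$. A regular root is algebraically simple, and its complex continuation satisfies $\operatorname{Im}k'(G)\neq0$.

**Theorem 3.** *There are a bounded, simply connected $C^\infty$ domain $\Sigma$ and $G_*>0$ for which there is exactly one positive root $k_*$, and this root is regular.*

### Three lemmas

For Lipschitz domains, write $\Sigma_n\to\Sigma$ if, in fixed charts, the boundary graphs converge uniformly with bounded Lipschitz constants.

**Lemma 4.** *Suppose $\Sigma_n\to\Sigma$, or $\Sigma_n$ increases to a domain $\Sigma$ as in (F1). Then the forms $B_n$ can be represented on one space by holomorphic families "identity plus compact" that converge in norm, locally uniformly for $\operatorname{Re}\mu>0$. In particular, a regular root persists at nearby $(k,G)$.*

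*Proof.* Extend all functions by zero to a large disc. Every element of $X(\Sigma)$ is a strong limit of elements of $X(\Sigma_n)$, and weak limits of such elements lie in $X(\Sigma)$. Hence the Lax–Milgram solution operators $S_n$ of $A$ on $X(\Sigma_n)$ converge strongly. Likewise $\tau_n\to\tau$ in $H^1$. Since $H^1\subset L^4$ compactly, the remainders $K_n=B_n-A$ are compact and converge in norm. Thus $I+S_nK_n$ converges in norm. Holomorphy gives locally uniform convergence, with derivatives. ∎

Suppose now that $\Sigma$ is, up to a null set, a disjoint union of Lipschitz domains $D_j$. Let $X_0\subset X$ be defined by $\int_{D_j}\operatorname{div}v=0$ for all $j$, and let $\mathcal R$ act separately on each $D_j$. Let $C_0$ bound $\|\mathcal R\|$, all $|D_j|$ and $\|\nabla\tau\|_{L^2(D_j)}$, and the constants in $\|f\|_{L^6(D_j)}\le C\|\nabla f\|_{L^2(D_j)}$ for $f\in H^1_0(\Sigma)$.

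**Lemma 5.** *There is $s_0(C_0)>0$ such that $B$ is invertible on $X_0$ if $|s|+|\mu|\le s_0$ and $\operatorname{Re}\mu>0$. Moreover, if $v\in X_0$ satisfies*
$$|B(v,\zeta)|\le|\mu|F\|\nabla\zeta\|\quad(\operatorname{div}\zeta=0),\qquad |B(v,\mathcal Re)|\le F\|\nabla e\|\quad(e\in\operatorname{div}X_0),$$
*then $\|v\|_X\le C(C_0)F$.*

*Proof.* Testing with the conjugates of $v-\mathcal Rd$ and $\mathcal Rd$ gives
$$\|\nabla v\|\le C(F+\|\nabla d\|+s_0\|\nabla v\|),\qquad \|\nabla d\|\le C(F+s_0\|v\|_X).$$
Absorb the small terms and use the Fredholm alternative. ∎

With a single $D_j$, this excludes small positive roots. The energy inequality $\|\nabla u\|^2+k^2\|u\|^2\le G\|\nabla\tau\|\|u\|_{L^4}^2$ for $u=(v,w)$ excludes large ones. So the positive roots are finite in number, and they stay in a compact subset of $(0,\infty)$ when $\Sigma_n\to\Sigma$ and $G_n\to G$.

Given solutions of (2) and (3), define $\psi\in H^1_0$ and, on smooth boundary arcs, $g$ by
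$$-\Delta\psi=s(\mu\,v\cdot y+2de+v\cdot\nabla e),\qquad g=-\mu\,\partial_nv\cdot\partial_ny-\partial_nd\,\partial_ne+\partial_n\tau\,\partial_n\psi. \tag{4}$$

**Lemma 6.** *Deform $\Sigma$ with normal velocity $V$ supported in a smooth arc. If $k$, $G$ and a solution of (2) vary differentiably, then every solution of (3) satisfies*
$$\int_{\partial\Sigma}Vg+\dot k\,\partial_kB(v,y)+\dot G\,\partial_GB(v,y)=0 .$$

*Proof.* The derivatives $v',d',\tau'$ at fixed points have boundary values $-V\partial_nv$, $-V\partial_nd$, $-V\partial_n\tau$, and $\tau'$ is harmonic. Differentiate (2), multiply its first two equations by $\mu y$ and $e$, and integrate by parts using (3). Since $n\cdot\partial_nv=d=0$ on the boundary, the boundary terms give the first two terms of $g$. The terms containing $\tau'$ sum to $-\int\tau'\Delta\psi=\int_{\partial\Sigma}V\partial_n\tau\,\partial_n\psi$. The remaining terms are those with $\dot k$ and $\dot G$. ∎

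## 3. Expansions at a sharp corner

**Lemma 7.** *For every sufficiently small $\beta>0$, the following holds whenever $\Sigma$ coincides with $\{|x_2|<\beta x_1\}$ near $0$. Write $x=x_1$ along an edge.*

*(a) For solutions of (2) and (3),*
$$g=p(0)q(0)\mu^2x^2\big[\gamma_{00}+\gamma_{10}\mu x^2+(\gamma_{20}\mu^2+\gamma_{01}s)x^4+(\gamma_{30}\mu^3+\gamma_{11}\mu s)x^6\big]+o(x^8).$$

*(b) For solutions of (3) with $\mu=0$,*
$$q=q(0)\,(1+a_2s^2x^8+a_3s^3x^{12})+o(x^{12}).$$

*The coefficients are real and depend only on $\beta$. The numbers $\gamma_{00},\gamma_{10},\gamma_{01},\gamma_{11},a_2,a_3$ are nonzero.*

*Proof.* By (F2) and bootstrapping, all functions are $C^{20}$ up to the vertex. Put $x_2=\beta Y$. Multiply $\tau,v_1,y_1,d,e,\varphi,\psi,g$ by $\beta^{-2}$, multiply $v_2,y_2$ by $\beta^{-3}$, and multiply $s$ by $\beta^4$. The equations on $|Y|<x$ then depend polynomially on $\beta^2$. At $\beta=0$,
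$$\tau=\tfrac12(x^2-Y^2),\qquad L=-\partial_Y^2+s\tau,\qquad \partial_n=\pm\partial_Y .$$
Only first components contribute to $v\cdot y$ and $\partial_nv\cdot\partial_ny$. The second components of the vector equations become $p_Y=0$ and $q_Y+s\varphi\tau_Y=0$.

The homogeneous Taylor terms are obtained recursively from square linear systems: the Laplace and Stokes problems on polynomials of degree $n\ge2$ vanishing on the edges. These systems are injective at $\beta=0$. This is clear for the Laplace problem. A homogeneous Stokes solution has $p=cx^{n-1}$ and $v_1=-p'\tau$, and incompressibility gives $(x^3p')'=0$, so $c=0$.

Thus the Taylor coefficients are determined by $p(0)$ and $q(0)$. After normalizing these to $1$, they are real polynomials in $(\mu,s)$, continuous at $\beta=0$. Under dilation, $\mu$ has weight $2$ and $s$ has weight $4$. The coefficients of $v,d,e$ are divisible by $\mu$. When $\mu=0$, the term of $q$ linear in $s$ is $-s\tau^2/2$, which vanishes on the edges. This gives the stated forms. It remains to check nonvanishing at $\beta=0$.

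Write $\langle f\rangle=\int_0^xf\,dY$ and $t_n=\langle\tau^n\rangle$, so that $t_1=x^3/3$, $t_2=2x^5/15$ and $t_3=2x^7/35$. If $f$ is even in $Y$, vanishes on the edges and solves $-f_{YY}=F$, then $\partial_nf=-\langle F\rangle$ and $\langle f\rangle=\langle\tau F\rangle$.

(a) We calculate modulo $s^2$. At order zero, $v_1=-p'\tau$, $d=-\mu p\tau$, and $n\langle\tau^{n-1}v\cdot\nabla\tau\rangle=\mu t_np-(t_np')'$. Hence
$$\partial_nv_1=(x-st_2)p',\qquad \langle v_1\rangle=-(t_1-st_3)p',$$
$$\partial_nd=\mu xp-s[2\mu t_2p-(t_2p')'],\qquad \langle d\rangle=-\mu t_1p+\tfrac s2[3\mu t_3p-(t_3p')'].$$
The identity $\langle v_1\rangle'=\langle d\rangle$ becomes
$$(Wp')'=\mu Wp,\qquad W=t_1-\tfrac32st_3 .$$
For the adjoint, $q=q_w(x)(1-s\tau^2/2)$ and $-\partial_Y^2(y_1,e)=-(q_w',\mu q_w)(1-\frac32s\tau^2)$. So $q_w$ solves the same equation, $q_w=p$, and
$$\partial_n(y_1,e)=(p',\mu p)(x-\tfrac32st_2).$$
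Also $\partial_n\tau\,\partial_n\psi=s\mu x[t_2p'^2+\mu t_2p^2+(t_2pp')']$. Substitution in (4) gives
$$g=-\mu\,(x^2-\tfrac35sx^6)(p'^2+\mu p^2).$$
Since $p=1+\mu(x^2/8+3sx^6/560)+O(\mu^2)$, we find
$$(\gamma_{00},\gamma_{10},\gamma_{01},\gamma_{11})=(-1,\,-\tfrac5{16},\,\tfrac35,\,\tfrac9{56}).$$

(b) Use $H=x^2/2$ and $\tau$ as variables, and write the edge value as $q_w=1+a s^2H^4+a's^3H^6+\cdots$. Then $q=q_w-s\int_0^\tau\varphi\,d\tau$, and the first equation of (3) reads $Ly_1=-x\,\partial_Hq$. Since $\langle y_1\rangle=0$, testing with $F=L^{-1}1$ gives
$$\langle F\rangle\,\partial_Hq_w=s\langle FZ\rangle,\qquad Z=\int_0^\tau\partial_H\varphi\,d\tau. \tag{5}$$
Let $K=(-\partial_Y^2)^{-1}$. The identity
$$-\partial_Y^2\tau^n=n(2n-1)\tau^{n-1}-2n(n-1)H\tau^{n-2}$$
shows that $K$ preserves polynomials in $(H,\tau)$ with nonnegative coefficients, and that $K\tau^2=(\tau^3+2H\tau^2+8H^2\tau)/15$. We have $F=\tau-sK\tau^2+\cdots$. The coefficients of $1,s,s^2$ in $\varphi$ are
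$$\tau,\qquad -\tfrac32K\tau^2,\qquad aH^4\tau+K\big(\tfrac18\tau^4+\tfrac4{15}H\tau^3+\tfrac65H^2\tau^2\big).$$
So $Z=sZ_1+s^2Z_2+\cdots$, where at $H=1$
$$Z_1=-\tfrac1{15}\tau^3-\tfrac45\tau^2,\qquad Z_2\ge(2a+\tfrac{32}{25})\tau^2 .$$
At $H=1$ we also have $t_3/t_1=24/35$ and $t_4/t_1=64/105$. Order $s^2$ of (5) gives $4at_1=\langle\tau Z_1\rangle$, so $a=-232/1575$. Using $\langle K\tau^2\rangle=t_3$, order $s^3$ gives
$$6a't_1=\langle\tau Z_2\rangle-\langle Z_1K\tau^2\rangle+4at_3\ge(6a+\tfrac{32}{25})t_3>0 .\qquad∎$$

Fix such a $\beta$ from now on.

## 4. A resonant cross-section

**Proposition 8.** *Some simply connected polygon has a regular root.*

### One chamber

Let $D=\{|x_2|<\beta x_1,\ x_1<1\}$. For $\mu=0$ and small $s$, system (3) on $D$ has a unique solution with $\int q=|D|$, by perturbation from $(y,q,\varphi)=(0,1,\tau)$. It is symmetric about the axis and holomorphic in $s$, with real Taylor coefficients. Let $q(r)$ be its value on either long edge at $x_1=r$. Up to normalization $q=1-s\tau^2/2+O(s^2)$, so
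$$\log\frac{q(r)}{q(0)}=\sum_{n\ge2}\omega_n(r)s^n ,$$
with $\omega_n$ real analytic on $(0,1)$. If we renormalize so that $q(r_0)=1$ for some $r_0$, then
$$T(s):=\int_D\varphi=(1+bs+O(s^2))\int_D\tau,\qquad b=-\frac{3\int\tau^3}{2\int\tau}\ne0 .$$

By Lemma 7(b), the Taylor polynomials of degree $12$ of $\omega_2,\omega_3,\omega_4$ at $0$ are $a_2r^8$, $a_3r^{12}$ and $0$. Hence neither $\omega_3$ nor $2\omega_4-3b\omega_3$ is an affine function of $\omega_2$. By analyticity, there is $r_0\in(\frac12,1)$ at which $\omega_2'\neq0$ and both functions have nonzero second derivative with respect to $\omega_2$.

For $r_\pm$ near $r_0$, put $f_\pm=q(r_\pm)=1+O(s^2)$ and
$$\omega=\log(f_+f_-)=ts^2+c_3s^3+c_4s^4+\cdots.$$
Take $\omega_2(r_\pm)=\omega_2(r_0)\pm h$ with $h\neq0$ small. The coefficients of $\omega$ are then second differences, and
$$t=0,\qquad c_3\ne0,\qquad 2c_4\ne3bc_3. \tag{6}$$
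Moving $r_+$, we use $t$ as a small real parameter on which $\omega$ depends analytically.

### The chain

Let $D_1,\dots,D_{2N}$ be translates of $D$ for odd indices and of $-D$ for even indices. Each has an *entry* on its lower long edge, at axial distance $r_0$ from its apex. It has an *exit* on its upper long edge, at axial distance $r_+$ for odd indices and $r_-$ for even indices. Define $f_j=f_\pm$ accordingly.

Place the entry of $D_{j+1}$ at the exit of $D_j$. Consecutive triangles lie on opposite sides of a common segment. The others are disjoint because $r_0,r_\pm>\frac12$. Open an aperture of length $2\varepsilon$ at each of the $2N-1$ junction points. This gives a simply connected domain $\Sigma_\varepsilon$ covered by (F1).

Let $\tau_0$ be the function $\tau$ of the separate triangles; it is Lipschitz. For $f\in H^1_0(\Sigma_\varepsilon)$, the integral of $|f|$ over an aperture is at most $C\varepsilon\|\nabla f\|$. The energy estimate therefore gives $\|\nabla(\tau-\tau_0)\|=O(\varepsilon)$. Once $\varepsilon$ is small, Lemma 5 applies with $s_0$ **independent of $N$**.

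Fix $N$, let $|s|<s_0/2$ be small, and put $\mu=\kappa\varepsilon^2$ with $\operatorname{Re}\kappa>0$.

In the plane slit along $\{x_2=0,\ |x_1|\ge1\}$, the classical Stokes aperture flow is
$$E=he_2-x_2\nabla h,\qquad \Pi=-2\partial_2h,\qquad h=\tfrac2\pi\operatorname{Re}\sqrt{1-(x_1+ix_2)^2}.$$
It vanishes on the slits. On the aperture it is normal, of one sign, and has unit flux. At infinity, $\nabla^mE=O(|x|^{-1-m})$ and $\Pi=\mp4/\pi+O(|x|^{-2})$. Put $R=\int|\nabla E|^2\in(0,\infty)$.

Let $E_j\in X(\Sigma_\varepsilon)$ be $\varepsilon^{-1}E(\cdot/\varepsilon)$, placed at the $j$th aperture, directed into $D_{j+1}$, and multiplied by a fixed cutoff $\chi$. Then
$$\varepsilon^2\|\nabla E_j\|^2\to R,\qquad \|E_j\|_{L^{3/2}}+\varepsilon^{1/2}\|E_j\|_{L^4}+\|\operatorname{div}E_j\|_{H^1}\le C .$$
For solenoidal $\zeta\in H^1_0(\Sigma_\varepsilon)$, we also have $|\int\nabla E_j:\nabla\zeta|\le C\|\nabla\zeta\|$. To see this, test the Stokes equation with $\chi\zeta$. On $\operatorname{supp}\nabla\chi$ all terms are bounded except the pressure constants $\mp4/(\pi\varepsilon^2)$. These multiply the flux of $\zeta$ through the aperture, which is zero.

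By Lemma 5, for each $m\in\mathbb C^{2N-1}$ there is a unique
$$v=\sum m_jE_j+\tilde v,\qquad \tilde v\in X_0,\qquad B(v,\cdot)|_{X_0}=0,$$
and $\|\tilde v\|_X\le C|m|$ uniformly in $\varepsilon$. The Schur complement of $B$ is $S_\varepsilon m=(B(v,E_j))_j$. We compute its limit.

Let $\mathcal P(e)=\ell(d,e)-s\int(v\cdot\nabla\tau)e$. If $e\in H^1_0(D_j)$ has mean zero, then $\mathcal P(e)=-\mu\ell(v,\mathcal Re)=O(\varepsilon)\|\nabla e\|$. So there are bounded constants $P_j$ such that
$$\mathcal P(e)=P_j\int e+O(\varepsilon)\|\nabla e\|\qquad\text{for all }e\in H^1_0(D_j).$$
The function $\operatorname{div}E_j$ vanishes near the aperture and has integrals $1$ and $-1$ over $D_j$ and $D_{j+1}$. Therefore
$$(S_\varepsilon m)_j=\kappa Rm_j+P_j-P_{j+1}+o(1). \tag{7}$$

Next take the one-chamber solution $(y,q,\varphi)$ in $D_j$. Since $y$ is solenoidal, $\ell(v,y)=0$. Replacing $\tau$ by $\tau_0$ and $\mu$ by $0$ in the next line costs $O(\varepsilon^{1/2})$. Integration by parts with (3) thus gives
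$$TP_j=\mathcal P(\varphi)-\ell(v,y)+o(1)=\int_{\partial D_j}(q\,v\cdot n-v\cdot\partial_ny+d\,\partial_n\varphi)+o(1).$$
Only the apertures contribute. There the traces of $\tilde v$ and $d$ are bounded in $L^2$, the fields $E_i$ are normal, and $n\cdot\partial_ny=0$. Hence
$$TP_j=f_jm_j-m_{j-1}+o(1),\qquad m_0=m_{2N}=0. \tag{8}$$
By (7) and (8), $TS_\varepsilon$ converges, locally uniformly in $(s,\kappa)$, to the tridiagonal matrix
$$(Jm)_j=(\nu+1+f_j)m_j-m_{j-1}-f_{j+1}m_{j+1},\qquad \nu=\kappa RT(s).$$

### The resonance

The leading minors of $J$ of odd size satisfy
$$J_{2n+1}=\delta J_{2n-1}-e^\omega J_{2n-3},\qquad \delta=\nu^2+(2+f_++f_-)\nu+1+e^\omega,$$
with $J_{-1}=0$ and $J_1=\nu+1+f_+$. Thus $\det J=J_1e^{(N-1)\omega/2}U_{N-1}(\delta e^{-\omega/2}/2)$, where $U_{N-1}$ is the Chebyshev polynomial of the second kind. It has a simple zero at $\cos(\pi/N)$. We therefore seek a zero, with $s=i\lambda$, of
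$$\mathcal D(\lambda,\kappa,t)=\tfrac12e^{-\omega/2}\big(\nu^2+(2+f_++f_-)\nu\big)+\cosh\tfrac\omega2-\cos\tfrac\pi N .$$

The equation $\operatorname{Re}\omega=0$ defines a curve $t=c_4\lambda^2+O(\lambda^4)$. On it, $\operatorname{Im}\omega=-c_3\lambda^3+O(\lambda^5)$. So for large $N$ there is a point of this curve with $\omega=\pm2\pi i/N$ and $\lambda>0$, and $\lambda\to0$ as $N\to\infty$. At that point $\mathcal D(\lambda,0,t)=0$ and $\partial_s\omega=3c_3s^2+2c_4s^3+O(s^4)$. Up to nonzero real factors, the derivatives $\partial_\lambda\mathcal D$, $\partial_\kappa\mathcal D$, $\partial_t\mathcal D$ are
$$1+\frac{2c_4}{3c_3}i\lambda+O(\lambda^2),\qquad 1+bi\lambda+O(\lambda^2),\qquad i+O(\lambda),$$
with errors uniform in $N$.

Fix $N$ large. The first and third numbers are independent over $\mathbb R$, so the zero continues to some small $\kappa>0$, with $\lambda$ and $t$ adjusted. Fix that $t$. By (6), the first two numbers are independent, so the zero is nondegenerate in $(\lambda,\kappa)$.

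Holomorphic convergence gives a nearby nondegenerate zero of $\det S_\varepsilon$ for small $\varepsilon$. Since $(\lambda,\kappa)=(kG,k^2/\varepsilon^2)$ is a change of coordinates, $\Sigma_\varepsilon$ has a regular root. Exhaust $\Sigma_\varepsilon$ by simply connected polygons and apply Lemma 4. This proves Proposition 8. ∎

## 5. Removing the other roots: proof of Theorem 3

Consider triples $(\Sigma,G,k_1)$, where $\Sigma$ is a bounded simply connected Lipschitz domain whose boundary contains a segment, and $k_1$ is a regular root at $G$. They exist by Proposition 8. Choose an *extremal* triple as follows:

1. minimize the total algebraic multiplicity of the positive roots;
2. subject to this, maximize the number of distinct positive roots;
3. subject to both, minimize the sum of their kernel dimensions.

Perturb $\Sigma$ slightly within this class, and adjust $G$ so that the regular root persists. By Lemma 4 and (F3), each positive root becomes a cluster of complex roots, and no other positive roots appear. Condition 1 forces each cluster to be real. Condition 2 forces it to be a single point. Condition 3 forces its kernel dimension to be unchanged. So the perturbed triple is again extremal.

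Under smooth deformations, the Piola transform identifies the spaces $X$. Then $G$ varies smoothly by the implicit function theorem. Each root varies smoothly because it is the mean of its cluster. The kernels of (2) and (3) vary smoothly because their dimensions are constant.

Suppose there is a second positive root $k\ne k_1$. Fix nonzero solutions of (2) and (3) at $k$. We derive a contradiction in three steps.

**Step 1. We may assume $p(a)q(a)\ne0$ at a point $a$ of a smooth boundary arc.**

Let $U=G\tau$. The three-dimensional mode $u$ solves
$$-\Delta u+\nabla p=F,\qquad\operatorname{div}u=0,\qquad F=-U\partial_zu-(u\cdot\nabla U)e_3. \tag{9}$$
The adjoint mode solves the same system, with wave number $-k$ and $F=U\partial_zu-u_3\nabla U$. In the two cases, $\operatorname{div}F$ equals $-2\partial_zu\cdot\nabla U$ and $(\partial_zu-\nabla u_3)\cdot\nabla U+Gu_3$. We treat them together.

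Let $I\subset\{x_2=0\}$ be a small part of the boundary segment, with $\Sigma$ above it. Put $\sigma=\partial_2u|_I$, so $\sigma_2=0$. Move the boundary to $x_2=tV(x_1)$, with $V\in C_c^\infty(I)$. Primes denote $t$-derivatives of the amplitudes at fixed points. Then $u'=-V\sigma$ on $I$. Elliptic regularity gives, near $I$ and for large $m$,
$$\|u'\|_{H^{m+1}}+\|\tau'\|_{H^{m+1}}+\|p'\|_{H^m}+|\dot k|+|\dot G|\le C\|V\|_{H^{m+1/2}}.$$
All Sobolev memberships in this step carry the same bound.

If $f\in H^{m+1}$ and $\Delta f\in H^m$, then locally $x_2\nabla f\in H^{m+1}$, because this function has zero trace and Laplacian in $H^{m-1}$. This applies to $\tau'$ and $u_3'$. Since $u$ vanishes on $I$, it follows that $F_2'$ and $x_2(\operatorname{div}F)'$ lie in $H^{m+1}$.

The function $\theta=u_2'-x_2p'/2$ vanishes on $I$. Up to smooth terms, it satisfies $\Delta\theta=-F_2'-\frac12x_2(\operatorname{div}F)'$. Hence $\theta\in H^{m+3}$, and $p'-2\partial_2u_2'\in H^{m+3/2}(I)$. On $I$, incompressibility gives
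$$\partial_2u_2'=\partial_1(V\sigma_1)\pm ikV\sigma_3,\qquad \partial_2p=-\partial_1\sigma_1\mp ik\sigma_3 .$$
So the derivative of the pressure on the moving wall is
$$\dot p[V]=p'+V\partial_2p=2\sigma_1\partial_1V+(\partial_1\sigma_1\pm ik\sigma_3)V+r,\qquad \|r\|_{H^{m+3/2}}\le C\|V\|_{H^{m+1/2}}.$$

Suppose that $p=0$ on $I$ and $\dot p[V]=0$ on $I$ for all $V$. Taking $V=\chi e^{inx_1}$, by linearity, and letting $n\to\infty$ gives first $\sigma_1=0$ and then $\sigma_3=0$. Thus $u,\nabla u,\nabla p$ vanish on $I$, contradicting (F4).

Hence on some subinterval, either $p$ or some $\dot p[V_1]$ is nowhere zero. Apply the same argument to $q$ on that subinterval, obtaining $V_2$. A small deformation along a suitable linear combination of $V_1$ and $V_2$ makes both pressures nonzero at one point.

**Step 2. We may assume $p(0)q(0)\ne0$ at a corner as in Lemma 7.**

Form $\Sigma_\delta$ by adding at $a$ a triangular spike of height $\delta$, with the angle of Lemma 7 and with axis along the normal. Then $\Sigma_\delta\to\Sigma$, so the triple stays extremal, and there are modes $u_\delta\to u$ in $H^1$. We claim that their pressures at the apex converge to $p(a)$. The same proof applies to $q$.

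The integral of $|f|$ over the mouth of the spike is at most $C\delta\|\nabla f\|$ for $f\in H^1_0(\Sigma_\delta)$. As in §4, $\|\nabla(\tau_\delta-\tau)\|=O(\delta)$.

Let $(\tilde u_\delta,\tilde p_\delta)$ solve the Stokes system (9) on $\Sigma$, with wave number $k_\delta$ and force computed from $u_\delta$ and $G_\delta\tau$. These forces converge in $L^{4/3}(\Sigma)$, and in $L^4$ near $a$. So $(\tilde u_\delta,\tilde p_\delta)\to(u,p)$ in $C^1\times C^0$ near $a$. Extend $\tilde u_\delta$ into the spike by $0$, and $\tilde p_\delta$ by $p(a)$. The traction jump on the mouth is bounded. The energy estimate and (F1) give
$$\|\nabla(u_\delta-\tilde u_\delta)\|+\|p_\delta-\tilde p_\delta\|\le C\delta ,$$
where the axial equation controls the mean pressure because $k\neq0$.

Now consider $\delta^{-1}(u_\delta-\tilde u_\delta)(a+\delta\,\cdot)$ and $(p_\delta-\tilde p_\delta)(a+\delta\,\cdot)$. Along a subsequence, the horizontal velocity and the pressure converge weakly to a pair $(Z,Q)$ on the union $\mathcal H$ of a half-plane and a symmetric spike. We have $\nabla Z,Q\in L^2$, $\operatorname{div}Z=0$, $Z|_{\partial\mathcal H}=0$, and
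$$\int\nabla Z:\nabla\zeta-\int Q\operatorname{div}\zeta=c\int_{\rm mouth}\zeta_{\rm tan}\qquad(\zeta\in C_c^\infty(\mathcal H)).$$
The right side is tangential because $n\cdot\partial_nu(a)=0$ and the pressure jump tends to zero. The lower-order terms vanish under the scaling.

This problem has at most one solution, by Hardy's inequality and the energy identity. Reflection in the axis of the spike reverses its right side. Hence $Q$ is odd. By (F2), the rescaled pressures are bounded in $H^2$ near the apex, so they converge uniformly there. Since $Q$ vanishes at the apex, the claim follows. Fix a small $\delta$.

**Step 3. The contradiction.**

Write $k_2=k$, and let $g_1,g_2$ be the densities (4) for the two roots. By Lemma 6, for $V$ supported in an edge of the spike, the vector $(\int Vg_1,\int Vg_2)\in\mathbb C^2$ is a real combination of three fixed vectors, with coefficients $\dot k_1,\dot k_2,\dot G$. Choose $(c_1,c_2)\ne0$ so that $\operatorname{Re}(c_1\xi_1+c_2\xi_2)=0$ for each of these three vectors $\xi$. Regularity of $k_1$ forces $c_2\ne0$. We obtain
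$$\operatorname{Re}(c_1g_1+c_2g_2)=0\quad\text{on the edge}.$$
Put $C_j=c_jp_j(0)q_j(0)k_j^4$ and apply Lemma 7(a). The coefficients of $x^2$ and $x^4$ give
$$\sum\operatorname{Re}C_j=\sum k_j^2\operatorname{Re}C_j=0,$$
so both real parts vanish. The coefficients of $x^6$ and $x^8$ then give
$$\sum k_j\operatorname{Im}C_j=\sum k_j^3\operatorname{Im}C_j=0 .$$
Thus $C_2=0$, contradicting Step 2.

So an extremal triple has only one positive root. Approximate its domain by smooth simply connected domains $\Sigma_n\to\Sigma$ [18]. By Lemma 4 and (F3), the regular root persists and no other positive root appears. This proves Theorem 3. ∎

## 6. Proof of Theorem 2

Take $\Sigma$, $G_*$, $k_*$ from Theorem 3, and set $\Phi_*=G_*\int\tau$. Seek a perturbation $X$ of $(G\tau e_3,-Gz)$ that is $2\pi$-periodic in $\theta=kz$. The equations define a smooth map $\mathcal N(X,k,G)$, with $\mathcal N(0,k,G)=0$, from $(H^2\cap H^1_0)\times(H^1/\mathbb R)$ to $L^2\times\{g\in H^1:\int g=0\}$. Its linearization is a compact perturbation of the Stokes isomorphism.

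At $(k_*,G_*)$, the zeroth Fourier mode is invertible: it is a planar Stokes problem followed by a Poisson problem. The modes $|n|\ge2$ are invertible by Theorem 3. So the kernel and cokernel have real dimension two.

Let $X_0\ne0$ lie in the kernel, and let $X_1$ range over a complement of the kernel. Consider the smooth equation
$$a^{-1}\mathcal N(a(X_0+X_1),k,G)=0 .$$
At $a=0$, its $k$- and $G$-derivatives project onto the cokernel $\mathbb C$ as a common nonzero multiple of $\partial_kB(v,y)$ and $\partial_GB(v,y)$. These span $\mathbb C$ over $\mathbb R$. The implicit function theorem gives a solution $(X_1,k,G)$ for every small $a$. For $a\ne0$ its first Fourier mode is nonzero, and it is smooth by elliptic regularity.

For Navier slip, replace $X(\Sigma)$ by $\{v\in H^1:v\cdot n=0,\ \operatorname{div}v\in H^1\}$. Replace $\tau$ by the solution with $\partial_n\tau+\alpha\tau=0$, which converges to the Dirichlet solution in $H^1$ as $\alpha\to\infty$. The form $B$ acquires the penalty $\alpha\int_{\partial\Sigma}(\mu v\cdot y+de)$ and a compact boundary curvature term (cf. [13, §3.1]). The solution operators of the penalized form $A$ converge strongly to the Dirichlet one, so the proof of Lemma 4 applies.

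Thus the regular root persists for large $\alpha$. Its higher multiples are not roots, by this convergence and the uniform energy bound at large $k$. The zeroth mode is invertible because $\alpha>0$. The same bifurcation argument applies. ∎

## 7. Proof of Theorem 1

We use two more standard results.

**(F5) Cylindrical ends** [15, Chapters 3–5]. Consider the linearization of (1) on a domain with two outlets, acting from $(H^2\cap H^1_0)\times H^1$ to $L^2\times H^1$ with weights $e^{-b_\pm z}$ at $\pm\infty$. Each strip $|\operatorname{Im}k|\le C$ contains finitely many eigenvalues $k$ of the outlet problems, locally uniformly in the coefficients. The operator is Fredholm if no eigenvalue of the corresponding outlet has $\operatorname{Re}(ik)=b_\pm$. In that case it is invertible if it is translation invariant and $b_+=b_-$. Lowering $b_+$ lowers the index, and lowering $b_-$ raises it, by the total algebraic multiplicity crossed. Elements of the cokernel are smooth solutions of the adjoint Dirichlet problem.

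**(F6) Sard–Smale theorem** [17]. The critical values of a smooth Fredholm map between separable Banach manifolds form a meagre set. In particular, a map of negative index has meagre image.

### The outlets

The eigenvalue $k=0$ has algebraic multiplicity two. Indeed, consider a linearized solution that is polynomial in $z$, and subtract a multiple of $(\tau e_3,-z)$ to make its flux zero. The top coefficient $(v,w)$ of its velocity satisfies the homogeneous planar Stokes system for $v$, so $v=0$. Then $\Delta w$ is constant and $\int w=0$, so $w=0$. Only a constant pressure remains.

Hence there is $\delta>0$ such that, for $G$ near $G_*$, the only eigenvalues with $|\operatorname{Im}k|\le2\delta$ are $0$ and the simple pair $k(G)$, $-\overline{k(G)}$. The sign of $\operatorname{Im}k(G)$ changes at $G_*$.

By scaling, the section $\rho\Sigma$ with flux $\Phi$ is equivalent to $\Sigma$ with flux $\Phi/\rho$. For $\Phi\in\mathcal I=(\rho_1\Phi_*,\rho_2\Phi_*)$, the two sections therefore lie on opposite sides of the crossing. Label them $\rho_\pm\Sigma$ so that the critical pair has $\operatorname{Re}(ik)>0$ in the outlet $z\to+\infty$ and $\operatorname{Re}(ik)<0$ in the outlet $z\to-\infty$.

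Let $\Omega_0$ have sections $\rho(z)\Sigma$, where $\rho$ interpolates smoothly between $\rho_-$ and $\rho_+$ on $[-1,1]$. Fix a small ball $\mathcal O$, centred on $\partial\Omega_0$, with closure in $\{|z|<1\}$. Choose $h_n\in C_c^\infty(\mathcal O;\mathbb R^3)$ with $\|h_n\|_{C^n}\le1$ and with span dense in every $C^m$ norm. For $t$ in a small ball $\mathcal T\subset\ell^1$, put
$$\Omega_t=\Big(\mathrm{id}+\sum t_nh_n\Big)\Omega_0 .$$
These domains are $C^\infty$. It suffices to prove that, for $t$ outside a meagre set, Leray's problem in $\Omega_t$ has no solution with $\Phi\in\mathcal I$.

### Every solution converges exponentially

Fix an outlet, and let $\mathcal L$ be the linearization at its Poiseuille flow $P$. Let $\mathcal V$ be the space of solenoidal $H^1_0$ fields in the full cylinder. Then
$$\|\nabla w\|\le C\|\mathcal Lw\|_{\mathcal V^*}\qquad(w\in\mathcal V). \tag{10}$$
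To prove this, take the Fourier transform in $z$. Large $|k|$ is controlled by the energy inequality. Failure along a bounded sequence $k_n\to k$ would give, by Gårding's inequality and compactness, a nonzero mode with real wave number $k$ and zero flux. Here test fields $\zeta$ are adjusted by $-i(k_n-k)(\mathcal R\zeta_3,0)$. No such mode exists, so (10) holds.

Let $u$ solve Leray's problem and put $w=u-P$, say in the outlet $z\to+\infty$. Then $w$ has zero flux. Local Stokes estimates show that $w\to0$ in $H^2$ on unit slabs, and hence uniformly.

For a function $a(z)$, the operator $M_aw=aw-a'(\mathcal Rw_3,0)$ preserves solenoidal fields of zero flux. Apply (10) to $M_aw$, and move $M_a$ onto the test field. If $a\ge0$ is supported in $z\ge Z$ and $a_1=|a'|+|a''|$, we obtain
$$\|a\nabla w\|\le C\|a_1\nabla w\|+C\sup_{z\ge Z}|w|\,\|(a+a_1)\nabla w\| .$$
Take $a=\chi(z-Z)\exp(-\eta\sqrt{1+(z-z_0)^2})$, where $\chi$ is a smooth step function, $Z$ is large and $\eta$ is small. After absorption, only a term $O(e^{-\eta z_0})$ from $\operatorname{supp}\chi'$ remains.

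So $w$ decays exponentially. By local estimates, the same holds for $w$ in $H^2$, and in $H^1$ for the pressure deviation minus a constant.

### The index is negative

Pull the equations back to $\Omega_0$, and multiply them by the Jacobian. Fix a smooth pair $(u_0,p_0)$, with $u_0=0$ on the wall, equal to the unit-flux Poiseuille solutions for large $|z|$. Up to a pressure constant, every solution has the form
$$u=\Phi u_0+\tilde u,\qquad p=\Phi p_0+c\chi(z)+\tilde p,\qquad \tilde u\in H^2_\eta\cap H^1_0,\quad\tilde p\in H^1_\eta,$$
for all small $\eta>0$. The subscript denotes the weight $e^{\eta|z|}$. By taking a countable union, we may restrict $\Phi$ to an open interval compactly contained in $\mathcal I$ and fix a small $\eta$.

With $X=(\tilde u,\tilde p,c,\Phi)$, the equations become $\mathcal F(t,X)=0$, where $\mathcal F$ is a smooth map into $L^2_\eta\times\{g\in H^1_\eta:\int g=0\}$.

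We compute the index of $D_X\mathcal F$. The terms containing $\tilde u$ as a coefficient are compact. With $b_+=b_-=\delta$, the operator in (F5) has index zero, by deformation to the straight pipe at $\Phi_*$. Lowering $b_-$ to $\eta$ crosses nothing. Lowering $b_+$ to $-\eta$ crosses the critical pair and the double eigenvalue $0$, so the index becomes $-4$. The unknown $c$, the restriction $\int g=0$, and the unknown $\Phi$ each add one. Hence
$$\operatorname{ind}D_X\mathcal F=-1. \tag{11}$$

### Generic nonexistence

Consider a zero of $\mathcal F$ at which $\dim\ker D_X\mathcal F=n$. By (11) and (F5), a complement of the range is spanned by $f_0,\dots,f_n$, which we can take smooth and compactly supported in $\Omega_0$. Choose a linear map $l(X)\in\mathbb R^n$ that is injective on the kernel, built from $c$, $\Phi$ and integrals against test functions. The implicit function theorem solves
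$$\mathcal F(t,X)=\sum\gamma_if_i,\qquad l(X)=\xi$$
locally for $X$ and $\gamma$ as smooth functions of $(t,\xi)\in\mathcal T\times\mathbb R^n$. The nearby zeros with kernel dimension $n$ form the set
$$S=\{\gamma=0,\ \partial_\xi\gamma=0\}.$$
Countably many such sets cover all zeros. So it suffices to show that $S$ has meagre projection to $\mathcal T$.

Define a functional $(y,q)$, smooth in $(t,\xi)$, by requiring that $\langle(y,q),f_i\rangle=\delta_{i0}$ and that $(D_X\mathcal F)^*(y,q)$ be a combination of the components of $l$. By elliptic regularity it is smooth up to the wall, with $y=0$ there. Near the wall, with the appropriate sign of $q$, it solves
$$-\Delta y-(u\cdot\nabla)y+\sum_jy_j\nabla u_j+\nabla q=0,\qquad\operatorname{div}y=0. \tag{12}$$
At points of $S$, this equation holds throughout $\Omega_t$, and $y\not\equiv0$. Let $\sigma=\partial_nu$ and $\sigma^*=\partial_ny$. Both are tangent to the wall.

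For a variation of $t$ with normal velocity $V$, Green's formula gives $\partial_t\gamma_0=\pm\int_{\partial\Omega_t}V\sigma\cdot\sigma^*$ on $S$. Where $\partial_t\gamma_0\ne0$, the set $\{\gamma_0=0\}$ is a hypersurface, and the points of $S$ are critical for its projection to $\mathcal T$. By (F6), they have meagre image.

At every other point of $S$, we have $\sigma\cdot\sigma^*=0$ on the wall in $\mathcal O$. So on some disc $O$ from a fixed countable base of this part of the wall, one of the following holds:

- (A) $\sigma\cdot\sigma^*=0$, and neither factor vanishes anywhere;
- (B) $\sigma=0$;
- (C) $\sigma^*=0$.

Let $\Psi(t,\xi)\in C(\overline O)$ be the pullback of $\sigma\cdot\sigma^*$, $\sigma$ or $\sigma^*$, respectively. **We claim that $D\Psi$ has infinite rank at the point.**

Granting this, $\{\Psi=0\}$ lies locally in a submanifold of codimension $n+1$ in $\mathcal T\times\mathbb R^n$. Its projection to $\mathcal T$ has index $-1$, and so has meagre image. A countable union then finishes the proof.

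To prove the claim, we may by density use any $V\in C_c^\infty(O)$. The derivatives $u',y'$ at fixed points have boundary values $-V\sigma$ and $-V\sigma^*$, and
$$\dot\sigma=\partial_nu'+V\partial_n^2u,\qquad \dot\sigma^*=\partial_ny'+V\partial_n^2y .$$
Near the wall, $u'$ and $y'$ solve Stokes systems with lower-order terms. In the derivative of (12), write $\sum y_j\nabla u_j'=\nabla(y\cdot u')-\sum u_j'\nabla y_j$ and absorb the gradient into the pressure. Then $u'$ enters without derivatives.

*Case (A).* In the half-space $x_3>0$, the Stokes solution with tangential boundary value $a\,e^{i\zeta\cdot x}$ is
$$\Big(a-\frac{x_3}{|\zeta|}(\zeta\cdot a)(\zeta,i|\zeta|)\Big)e^{i\zeta\cdot x-|\zeta|x_3}.$$
So the map from tangential data to the tangential part of the normal derivative has principal symbol $|\zeta|I+\zeta\otimes\zeta/|\zeta|$. Up to an operator bounded on $H^{m+1/2}$ for all large $m$, the map $V\mapsto\dot\Psi$ is therefore pseudodifferential of order one, with symbol
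$$-2(\zeta\cdot\sigma)(\zeta\cdot\sigma^*)/|\zeta| .$$
This symbol is not identically zero. Testing with $V=\chi e^{ij\zeta\cdot x}$ as $j\to\infty$ shows that the rank is infinite.

*Cases (B) and (C).* Now $u'$, respectively $y'$, has zero boundary value. By elliptic regularity, its normal derivative is bounded in $H^{m+3/2}$ by $C\|V\|_{H^{m+1/2}}$. So $V\mapsto\dot\Psi$ is a compact perturbation of multiplication by $\partial_n^2u$, respectively $\partial_n^2y$. Finite rank would force this multiplier to vanish on $O$. Then the velocity, its gradient and its Laplacian vanish on $O$, and the equation shows that the pressure gradient does too. By (F4), $u\equiv0$ or $y\equiv0$. Both are impossible, the first because $\Phi\ne0$.

This proves the claim. By Baire's theorem there are arbitrarily small $t\in\mathcal T$ for which Leray's problem in $\Omega_t$ has no solution for any $\Phi\in\mathcal I$. Theorem 1 follows. ∎

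## References

1. C. J. Amick, Steady solutions of the Navier–Stokes equations in unbounded channels and pipes, *Ann. Scuola Norm. Sup. Pisa* (4) 4 (1977), 473–513.
2. N. Aronszajn, A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order, *J. Math. Pures Appl.* 36 (1957), 235–249.
3. M. Dauge, Stationary Stokes and Navier–Stokes systems on two- or three-dimensional domains with corners I, *SIAM J. Math. Anal.* 20 (1989), 74–97.
4. G. P. Galdi, *An Introduction to the Mathematical Theory of the Navier–Stokes Equations: Steady-State Problems*, 2nd ed., Springer, 2011.
5. G. P. Galdi, F. Gazzola, M. V. Korobkov, X. Ren, G. Sperone, On the uniqueness and structural stability of Couette–Poiseuille flow in a channel for arbitrary values of the flux, arXiv:2602.16460.
6. I. C. Gohberg, E. I. Sigal, An operator generalization of the logarithmic residue theorem and the theorem of Rouché, *Math. USSR Sb.* 13 (1971), 603–625.
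7. N. Hatano, D. R. Nelson, Localization transitions in non-Hermitian quantum mechanics, *Phys. Rev. Lett.* 77 (1996), 570–573.
8. D. Henry, *Perturbation of the Boundary in Boundary-Value Problems of Partial Differential Equations*, Cambridge Univ. Press, 2005.
9. K. Kirchgässner, Wave-solutions of reversible systems and applications, *J. Differential Equations* 45 (1982), 113–127.
10. V. A. Kondrat'ev, Boundary problems for elliptic equations in domains with conical or angular points, *Trans. Moscow Math. Soc.* 16 (1967), 227–313.
11. O. A. Ladyzhenskaya, V. A. Solonnikov, Determination of solutions of boundary value problems for stationary Stokes and Navier–Stokes equations having an unbounded Dirichlet integral, *Zap. Nauchn. Sem. LOMI* 96 (1980), 117–160.
12. Z. Li, N. Liu, T. Zhou, A refined uniqueness result of Leray's problem in an infinite-long pipe with the Navier-slip boundary, *J. Differential Equations* 461 (2026), 114108.
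13. Z. Li, Z. Wu, Refined critical flux bounds for Leray's problem in a pipe with the Navier-slip boundary, arXiv:2611.16668.
14. C. B. Morrey, On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations I, II, *Amer. J. Math.* 80 (1958), 198–237.
15. S. A. Nazarov, B. A. Plamenevsky, *Elliptic Problems in Domains with Piecewise Smooth Boundaries*, de Gruyter, 1994.
16. K. Sha, Y. Wang, C. Xie, Rigidity of Hagen–Poiseuille flows in a straight pipe, arXiv:2612.01767.
17. S. Smale, An infinite dimensional version of Sard's theorem, *Amer. J. Math.* 87 (1965), 861–866.
18. G. Verchota, Layer potentials and regularity for the Dirichlet problem for Laplace's equation in Lipschitz domains, *J. Funct. Anal.* 59 (1984), 572–611.
19. Y. Wang, C. Xie, Uniform structural stability of Hagen–Poiseuille flows in a pipe, *Comm. Math. Phys.* 393 (2022), 1347–1410.
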